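# Simultaneous monomialization in every characteristic for valuations of transcendence defect at most one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Decaup proved that, in characteristic zero, one countable sequence of blow-ups along a valuation monomializes every element of a regular local ring essentially of finite type over a field. We prove such a theorem in positive and mixed characteristic, in every dimension and every rank, for all valuations of transcendence defect at most one. In particular, these valuations admit local uniformization on every quasi-excellent local domain, with no extension of the fraction field.

## 1. Introduction

Let $(A,\mathfrak m,k)$ be a noetherian local domain. Let $\nu$ be a valuation of its fraction field whose ring $V$ dominates $A$, and let $k_\nu$ be the residue field of $V$. The *transcendence defect* is
$$\delta(A,\nu)=\dim A-\operatorname{rat.rk}\nu-\operatorname{tr.deg}(k_\nu/k).$$
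It is nonnegative by Abhyankar's inequality [A1].

For $B\subset V$, write $B_\nu$ for the localization of $B$ at the centre of $\nu$. We abbreviate "regular system of parameters" to r.s.p.

- A *local blow-up* of $A$ is a ring $A[f_1,\dots,f_n]_\nu$ with $f_i\in V$.
- A *monoidal transform* of a regular ring $R$ is a ring $R[b/a]_\nu$, where $a,b$ are part of an r.s.p. and $\nu(a)\le\nu(b)$. It is regular. We call $a$ its *denominator*.
- A *transform* is the result of finitely many monoidal transforms.
- A *monomial* in some parameters is a unit times a product of their powers.

A *monomializing sequence* of $R$ is a chain $R=R_0\subset R_1\subset\cdots$ of monoidal transforms or equalities, with an r.s.p. $u^{(i)}$ of each $R_i$, such that every finite subset of $V\setminus\{0\}$ consists of monomials in $u^{(i)}$ for infinitely many $i$. In particular, $V=\bigcup R_i$.

### Previous results

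Decaup [D] constructs sequences monomializing every element of $R$ in characteristic zero. She treats rings essentially of finite type over $k$ with $k_\nu=k$. Using formal blow-ups, she also treats complete rings with valuations of rank one and certain valuations of rank two. In residue characteristic zero, existence for all quasi-excellent regular local rings follows from Hironaka and Temkin (see §7).

In residue characteristic $p$, the problem contains embedded local uniformization. The best results on local uniformization known to me are these.

- **Dimension at most three:** Abhyankar [A2], Cossart–Jannsen–Saito [CJS] and Cossart–Piltant [CP].
- **Any dimension, $\delta=0$:** for function fields, Knaf–Kuhlmann [KK1] (separable residue extension), Temkin [T2] and Cutkosky [C] (in general). Teissier [Te] treats excellent equicharacteristic domains with algebraically closed residue field. Arithmetic function fields are treated in [KK1] under separability and torsion-freeness hypotheses.
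- **Any dimension, $\delta>0$:** there are results assuming a dense Abhyankar subfield [KK2], or the absence of defect or of limit key polynomials [CM, SS]. Others require an extension of the function field [KK2, T2].

The preprint [Ti] announces resolution of varieties over perfect fields. I have not verified it and do not use it, and the later paper [M] still describes that problem as open. The announced result would give Theorem A below for such varieties. It does not cover mixed characteristic or general quasi-excellent rings.

### New results

A regular local ring is *unramified* if it contains a field, or if its residue characteristic $p$ is not in $\mathfrak m^2$.

**Theorem A.** *Let $A$ be a quasi-excellent local domain and $\nu$ a valuation of any rank dominating it. Assume that $\delta(A,\nu)\le1$ or that $\operatorname{char}k=0$.*

1. *$A$ has a regular local blow-up that has a monomializing sequence.*
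2. *If $A$ is regular and unramified, then $A$ itself has a monomializing sequence.*

**Theorem B.** *Let $R$ be any regular local ring, not necessarily excellent, and let $\nu$ have rank one. Then $R$ has a monomializing sequence in each of the following cases.*

1. *The values of some r.s.p. span a $\mathbb Q$-vector space of dimension at least $\dim R-2$.*
2. *$R$ is unramified and $\delta(R,\nu)\le1$.*

The characteristic zero clause of Theorem A is not new. It is included so that the theorem contains the existence statements of [D].

To my knowledge, the case $\delta=1$ is new in every dimension at least four. It includes valuations whose value group contains $\mathbb Z[1/p]$, and it needs no hypothesis on residue fields or on the defect of field extensions. For general quasi-excellent rings, even the case $\delta=0$ appears to be new. I do not settle the case $\delta\ge2$ in general, and I do not give explicit coordinates as [D] does.

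### Method and credits

The core is Theorem 4, which monomializes when all but two parameters have independent values. It combines Zariski's Perron transforms [Z] (the Puiseux packages of [D]) with Hironaka's polygon and his invariant $\beta$ (see [CJS]). The possible increase of $\beta$ is bounded by a derivation argument of the kind used by Moh and Cossart.

The usual obstruction is an infinite sequence of translations whose values stay bounded. Here it does not arise: between two decreases of $\beta$, each series of translations takes place in one noetherian ring, where bounded sets of values are finite.

The use of the implicit ideal follows [SS, D]. Lemma 11 and the induction on rank follow ideas of Novacoski–Spivakovsky [NS]. The countability argument in Lemma 16 comes from the last remark of [D].

## 2. Charts and moves

### Conventions

In §§2–6, $\nu:R\to[0,\infty]$ is a *semivaluation* on a noetherian local ring $(R,\mathfrak m,k)$. This means a valuation of rank at most one dominating $R/P$, where the prime $P=\nu^{-1}(\infty)$ is the *support*. Local blow-ups and transforms are formed inside $R_P$, with denominators outside the support. They do not change $R_P$.

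The semivaluation extends by continuity to $\hat R$, with the same value group and residue field. Its support there is denoted $H$, and $H\cap R=P$. Thus $\delta(\hat R/H)\le\delta(R/P)$. By the dimension inequality, $\delta$ does not increase under local blow-ups.

Let $(a,b,c)$ be an r.s.p. of a regular $R$, where $c$ is a tuple, and put $R'=R[b/a]_\nu$. Let $\varphi\in k[T]$ be the minimal polynomial of the residue of $b/a$, or $0$ if that residue is transcendental. Tildes denote lifts. Then
$$R'/(a,c)=k[T]_{(\varphi)},\qquad (a,c,\tilde\varphi(b/a))\text{ is an r.s.p. of }R',\tag{1}$$
where the last entry is omitted if $\varphi=0$.

We use the following standard facts about an r.s.p. $v$ of a regular local ring (see [CP, §2]).

- Every element has a finite *expansion* $\sum c_av^a$, with units $c_a$, in which no $v^a$ divides another. The exponents and the residues $\bar c_a$ are unique.
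- The element lies in a monomial ideal if and only if all these $v^a$ do.
- Positive real weights on $v$ define a valuation whose graded ring is a polynomial ring over $k$. Initial forms are read off from the expansion.

### Charts

Let $R$ be regular. A *chart* consists of an ideal $N\subset H$ and tuples $x=(x_1,\dots,x_s)$ and $u=(u_1,\dots,u_d)$ in $R$ such that:

- $S=\hat R/N$ is regular with r.s.p. $(x,u)$;
- the values $\nu(x_i)$ are finite and $\mathbb Q$-independent.

The *size* of the chart is $d$. A *basis* of $N$ is a generating tuple $w$ such that $(x,u,w)$ is an r.s.p. of $\hat R$. Since $R$ is dense in $\hat R$, the existence of a chart of given size depends only on $(\hat R,\nu)$.

Let $d(R)$ be the least size of a chart on a transform of $R$. A chart on $R$ is *minimal* if its size is $d(R)$. Some transform of $R$ has a minimal chart of size $d(R)$.

For $a\in\mathbb Q^s$ put $|a|=\sum a_i\nu(x_i)$. This map is injective. Inequalities between vectors are componentwise.

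**Lemma 1.** *In a minimal chart, let $y$ range over the elements for which $(x,y)$ is part of an r.s.p. of $S$. Then $\nu(y)$ takes finitely many values, all in $|\mathbb Q^s|$.*

*Proof.* If $\nu(y)=\infty$, we could add $y$ to $N$. If $\nu(y)$ were finite and outside $|\mathbb Q^s|$, we could add $y$ to $x$. Both contradict minimality.

In particular, $HS\subset(x)+\mathfrak m_S^2$. The ideals $\{\nu>\gamma\}$ of $S$ have intersection $HS$. By Chevalley's lemma, one of them lies in $HS+\mathfrak m_S^2$, so $\nu(y)\le\gamma$ for all $y$. That ideal has finite colength, so $\nu$ takes only finitely many values $\le\gamma$ on $S$. ∎

In particular, a minimal chart with $s=0$ has $d=0$ and $P=\mathfrak m$.

### Moves

We use a known strategy for Perron's algorithm, which I recall from work of Zeillinger and Goward. Let $v^a$ be a Laurent monomial in some parameters, with exponents of both signs. Blow up a pair of parameters carrying a largest and a smallest exponent. If their values differ, one of these two exponents is replaced by their sum. Hence the pair
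$$(\max a-\min a,\ \text{number of extreme entries})$$
decreases lexicographically. Eventually either the exponents no longer have both signs, or the two chosen parameters have equal values.

There are four *moves* on a minimal chart.

**(T)** Replace $u$ by another tuple in $R$ that gives a chart.

**(X)** Given finitely many $a\in\mathbb Q^s$ with $|a|\ge0$, clear denominators and apply the strategy to each in turn. Equal values never occur. In the new parameters $x'$, all these vectors are nonnegative.

**(P)** Let $y$ be an entry of $u$. Let $e\ge1$ be least with $e\nu(y)=|b|$ for some $b\in\mathbb Z^s$, and put $\tau=y^e/x^b$. Apply the strategy to $\tau$.

Since $\nu(\tau)=0$, its exponents always have both signs, so we reach two parameters of equal value. Their ratio is a primitive Laurent monomial of value zero, hence is $\tau^{\pm1}$. Blow up this pair.

We obtain parameters $x'$ such that $(x',\tau)$ is a basis of the group of Laurent monomials in $(x,y)$. The parameter $y$ is replaced by $y'=\tilde\varphi(\tau)$, with $\varphi\ne T$ as in (1). We have
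$$x^ay^j=x'^c\tau^t,\tag{2}$$
where $c$ and $t-j/e$ depend only on $\nu(x^ay^j)$. If $e=1$, we multiply the $x_i'$ by powers of $\tau$ to make them Laurent monomials in $x$. Then $t=j$.

**(D)** If $z$ is an entry of $u$, $a\in\mathbb N^s$ and $\nu(z)\ge|a|$, adjoin $z/x^a$ by dividing by one $x_i$ at a time.

In each case put $N'=N\hat R'$, with the same basis. By (1) we get a chart of size at most $d$. It therefore has size $d$ and is minimal. In particular, all residues that occur are algebraic over $k$.

After (P), the quotient of $S'$ by $x'$ and the other entries of $u$ is the completion of $k[T]_{(\varphi)}$. Here $\tau\mapsto T$, and $S$ maps to this quotient through $k$.

Every move has the following property:

$(*)$ Monomials in $x$, and all denominators used, become monomials in $x'$.

**Lemma 2.** *In a minimal chart the following hold.*

(a) *If one term of the expansion of $g\in S$ has smaller value than all the others, then moves make $g$ a monomial in $x'$.*

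(b) *After (X), a given nonzero $f\in S$ equals $x'^ag$ with $g\notin(x')$.*

(c) *After (X), finitely many given nonunit monomials in $x$ are divisible by $\pi'=x_1'\cdots x_s'$.*

*Proof.* For (a), apply (P) to each $u_j$, and then use (X) to make the least term divide the others. For (b), make the $x$-exponents in the expansion comparable. For (c), make $x_1\cdots x_s$ divide a high power of each monomial, and note that each $x_j'$ divides some $x_i$. ∎

## 3. A lemma on polynomials

Let $k$ be any field and $\varphi\ne T$ a monic irreducible polynomial in $k[T]$. Fix rationals $t_0\le t_1$ and put $\ell=(t_1-t_0)/\deg\varphi$. Let $L_i\subset k[T^{\pm1}]$ consist of the Laurent polynomials with exponents in $[it_0,it_1]$. Then
$$\operatorname{ord}_\varphi h\le i\ell\qquad\text{for }0\ne h\in L_i.\tag{3}$$

**Lemma 3.** *Let $\Phi=Z^\mu+\sum_{i\ge1}\Phi_iZ^{\mu-i}$ with $\Phi_i\in L_i$. Assume that $\Phi$ is not of the form $(Z-\rho)^\mu$ with $\rho\in k[T^{\pm1}]$. For $\theta\in k[T]$ write $\Phi(Z+\theta)=Z^\mu+\sum\Psi_iZ^{\mu-i}$, and put*
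$$\beta=\beta(\theta)=\min_i\ (\operatorname{ord}_\varphi\Psi_i)/i.$$

(a) *Either $\beta\le\ell$, or $\beta\le\ell+\frac12$ and $\beta\notin\mathbb Z$.*

(b) *If $\deg\varphi=1$ and $t_0\ge0$, then $\beta\le t_1$.*

*Proof.* Both claims hold if $\beta\le\ell$, so assume $\beta>\ell$. Extend $\operatorname{ord}_\varphi$ to a splitting field. The roots $\rho_j$ of $\Phi$ satisfy $\beta=\min_j\operatorname{ord}_\varphi(\rho_j-\theta)$.

Consider $\prod_{j\ne l}(U-\rho_j+\rho_l)$. Its $i$th coefficient is an isobaric polynomial of weight $i$ in the $\Phi_j$, so it lies in $L_i$. For $i\geq1$ its order is at least $i\beta>i\ell$, so it vanishes by (3). Thus all roots of $\Phi$ equal one element $\rho$.

Since $k[T^{\pm1}]$ is normal, the hypothesis gives $\rho\notin k(T)$. Hence $\operatorname{char}k=p>0$ and $\Phi=(Z^q-\sigma)^{\mu/q}$, where $q\ge p$ is a power of $p$ and $\sigma\in k[T^{\pm1}]$ is not a $p$th power. From $\sigma^{\mu/q}=\pm\Phi_\mu$ we get $\sigma\in L_q$. Also
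$$\operatorname{ord}_\varphi(\sigma-\theta^q)=q\beta.$$

Either some exponent of $\sigma$ is prime to $p$, or some coefficient is not in $k^p$. So $\partial\sigma\ne0$, where $\partial$ is $T\,d/dT$ or a derivation of $k$ acting on coefficients. In both cases $\partial\sigma\in L_q$.

Now $\partial\sigma=\partial(\sigma-\theta^q)$ has order at least $q\beta-1$, and at least $q\beta$ if $p\mid q\beta$. By (3), $\beta\le\ell+1/q$ and $\beta\notin\mathbb Z$. This proves (a).

In case (b), $\sigma$ is a polynomial in $\varphi$ of degree at most $qt_1$. If $\beta>t_1$, it is a truncation of $\theta^q$ in the variable $\varphi$. It is then a $q$th power, a contradiction. ∎

## 4. Charts of size at most two

**Theorem 4.** *In a minimal chart of size $d\le2$, every nonzero element of $S$ becomes a monomial in $x'$ after finitely many moves.*

*Proof.* By Lemma 2(b), it suffices to treat $g\notin(x)$. The *order* of $g$ will mean its order $\mu$ in $S/(x)$. We induct on $\mu$, for all such charts at once.

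If $\mu=0$, then $g$ is a unit; this covers $d=0$. Let $\mu\ge1$. We *win* if moves turn $g$ into a monomial in $x'$ times an element of order less than $\mu$. Write $u=(y,z)$. If $d=1$, write $u=z$ and omit $y$ throughout.

### Step 1. Either we win, or we can arrange that $z^\mu$ occurs in $g$

This is clear for $d=1$. For $d=2$, let $G_\mu(Y,Z)$ be the leading form of $g$ modulo $(x)$. If some linear form over $k$ does not divide $G_\mu$, take it as $Y$.

Otherwise $k$ is finite and $G_\mu$ has at least two distinct linear factors. We show that we win. By Lemma 1, choose $(y,z)$ with $\nu(y)+\nu(z)$ maximal and $\nu(y)\le\nu(z)$.

In the expansion $g=\sum c\,x^ay^jz^l$, keep the terms minimizing $\nu(x^ay^{j+l})$. Let $G=\sum\bar c\,Y^jZ^l$ be the sum over these terms. Then $G\ne0$ and $\deg G\le\mu$, and the part of $G$ of degree $\mu$ is $0$ or $G_\mu$.

Apply (P) to $y$, adjoin $z/y$ by (D), and apply (X). Then $S'/(x')$ is the completion of $k[T^{\pm1},U]$ at a maximal ideal $\mathfrak n$, where $\tau\mapsto T$ and $z/y\mapsto U$. By (2), $g=x'^cg'$, and the image $\Psi(T,U)$ of $g'$ satisfies
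$$\Psi(Y^e,Z/Y)=Y^nG(Y,Z)\qquad\text{for some }n\in\mathbb Z.$$

Suppose $\Psi\in\mathfrak n^\mu$. Then $G$ has multiplicity at least $\mu$ at a geometric point $(y_0,z_0)$ above $\mathfrak n$, with $y_0\ne0$. Hence $G=G_\mu(Y-y_0,Z-z_0)$. This is the only point of multiplicity $\mu$, so it is rational over the perfect field $k$.

The residue $z_0/y_0$ of $z/y$ is then $0$, since otherwise we could increase $\nu(z)$. So $\mathfrak n=(T-y_0^e,U)$.

Choose a term $Y^jZ^l$ of $G_\mu$ with $j>0$. The coefficient of $U^l$ in $\Psi$ is nonzero and vanishes to order at least $j$ at $y_0^e$. Its exponents lie in an interval of length $j/e$. Hence $e=1$.

The polynomial $G$ also contains $Z^l$, so $j\nu(y)=|a|$ for some $a\in\mathbb N^s$. Thus $\tau=y/x^b$ with $b\in\mathbb N^s$. Replacing $y$ by $y-\tilde y_0x^b$ increases $\nu(y)$, a contradiction. Therefore $g'$ has order less than $\mu$, and we win.

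### Points and vertices

From now on we use only that $g$ is a unit times $z^\mu$ modulo $(x,y)$. Steps 2–4 preserve this. After dividing by a unit, the expansion is
$$g=z^\mu+\sum c\,x^ay^jz^{\mu-i},\qquad1\le i\le\mu,\quad(a,j)\ne0.$$
The *point* of a term is $(a,j)/i$. A point $(\alpha,\beta)$ has *height* $\beta$ and *weight* $|\alpha|+\beta\nu(y)$.

Let $\lambda$ be the least weight, or $\infty$ if there are no points. If $\lambda>\nu(z)$, we win by Lemma 2(a). Otherwise the points of weight $\lambda$ form the *face*. Let $F\in k[X,Y,Z]$ be the initial form of $g$ for the weights $(\nu(x),\nu(y),\lambda)$. The face is *solvable* if $F=(Z-\Theta)^\mu$ with $\Theta\in k[X,Y]$.

For $v=(\alpha,\beta)\ne0$ put
$$Q_v=\{(\alpha^*,\beta^*)\in\mathbb Q_{\ge0}^{s+1}:\ \alpha^*\ge\alpha,\text{ and }\beta^*>\beta\text{ if }\alpha^*=\alpha\}.$$
A convex combination of points of $Q_v\cup\{v\}$ lies in $Q_v$ as soon as it involves a point of $Q_v$.

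We say that $g$ has *vertex* $v$ if $v$ is a point of $g$ and all its other points lie in $Q_v$. The *vertex polynomial* is $Z^\mu+\sum\bar c\,Z^{\mu-i}$, summed over the terms with point $v$. The vertex is *rigid* unless $v$ is integral and this polynomial is $(Z-c)^\mu$ with $c\in k$.

Multiplying a term with point in $Q_v\cup\{v\}$ by a parameter gives a term with point in $Q_v$, or a nonunit multiple of $z^\mu$. So a vertex and its polynomial can be verified on any presentation of $g$ as a sum of such terms. Terms with nonunit coefficients do not affect them.

### Step 2. Either we win, or translations of $z$ make the face unsolvable

Suppose $F=(Z-\Theta)^\mu$, and replace $z$ by $z-\tilde\Theta(x,y)$. The initial form becomes $Z^\mu$, so $\lambda$ strictly increases. The possible values of $\lambda$ have no finite accumulation point, and $\nu(z)$ is bounded by Lemma 1. After finitely many translations, either the face is unsolvable or $\lambda>\nu(z)$.

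*These translations preserve a rigid vertex $v$ and its polynomial.* Since $\Theta^\mu=\pm F(X,Y,0)$, the exponents of $\Theta$ lie in the convex hull of the face, hence in $Q_v\cup\{v\}$. If $v$ were one of them, with coefficient $c$, the vertex polynomial would be $(Z-c)^\mu$. So they all lie in $Q_v$. By convexity, every new term has its point in $Q_v$.

### Step 3. The effect of (P) on an unsolvable face

Let $d=2$. Let $B_0\le B_1$ be the extreme heights of an unsolvable face. Let $e,\varphi$ be the data of (P) for $y$, and put $\ell=(B_1-B_0)/(e\deg\varphi)$.

**Claim.** *After (P), (X) and a translation of $z$, the element $g$ has a rigid vertex $(\alpha',\beta')$ with $\alpha'\ne0$, and:*

(a) *either $\beta'\le\ell$, or else $\alpha'$ is integral, $\beta'\notin\mathbb Z$ and $\beta'\le\ell+\frac12$;*

(b) *if $e\deg\varphi=1$, then $\beta'\le B_1$.*

By (2), the terms of the face acquire $x'$-exponent $i\alpha'$, for a single vector $\alpha'\ne0$. After (X), all other terms except $z^\mu$ lie in the ideal
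$$J=(x'^az^{\mu-i}:\ 1\le i\le\mu,\ a\ge i\alpha',\ a\ne i\alpha').$$
Thus
$$g\equiv z^\mu+\sum_i c_i\,x'^{i\alpha'}z^{\mu-i}\pmod J,\tag{4}$$
where $c_i=0$ unless $i\alpha'$ is integral.

The image of $c_i$ in $S'/(x',z)$ is a Laurent polynomial $\Phi_i(T)$, and substitution (2) turns $F$ into $Z^\mu+\sum\Phi_iX'^{i\alpha'}Z^{\mu-i}$. So $\Phi_i\in L_i$ for some $t_0,t_1$ with $t_1-t_0=(B_1-B_0)/e$. If $e=1$, we may take $t_0=B_0$ and $t_1=B_1$.

Modulo $(x',z)$, each $c_i$ is zero or a unit times $y'^{\operatorname{ord}_\varphi\Phi_i}$. So (4) shows that $g$ has vertex $(\alpha',\min_i(\operatorname{ord}_\varphi\Phi_i)/i)$. If $\alpha'$ is not integral, this vertex is rigid, and its height is at most $\ell$ by (3).

Suppose $\alpha'$ is integral, and put $\Phi=Z^\mu+\sum\Phi_iZ^{\mu-i}$. If $\Phi=(Z-\rho)^\mu$ with $\rho\in k[T^{\pm1}]$, then $F=(Z-X'^{\alpha'}\rho)^\mu$. Normality gives $X'^{\alpha'}\rho\in k[X,Y]$, contradicting unsolvability. So Lemma 3 applies.

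For $\theta\in k[T]$, replacing $z$ by $z-\tilde\theta(\tau)x'^{\alpha'}$ preserves $J$ and the shape of (4). It replaces $\Phi(Z)$ by $\Phi(Z+\theta)$, so the vertex becomes $(\alpha',\beta(\theta))$.

By Lemma 3 we can choose $\theta$ with $\beta'=\beta(\theta)$ maximal. This vertex is rigid. Otherwise $\beta'$ is an integer and the vertex polynomial is $(Z-c)^\mu$ with $c\in k[T]/(\varphi)$, and adding $\tilde c\,\varphi^{\beta'}$ to $\theta$ increases $\beta(\theta)$. Lemma 3 now gives (a) and (b).

### Step 4. Reaching a terminal vertex

Call a rigid vertex $(\alpha,\beta)$ with $\alpha\neq0$ *terminal* if $\beta=0$, or if $\beta<1$ and $\alpha$ is integral.

For $d=1$ the face is a single point, so Step 2 and (X) give a terminal vertex.

For $d=2$, Steps 2 and 3 give a rigid vertex $v=(\alpha,\beta)$. Suppose it is not terminal. As long as possible, increase $\nu(y)$ by translations $y\mapsto y-cx^b$ with $c\in R$ and $0\ne b\in\mathbb N^s$. This stops by Lemma 1. All new terms have points in $Q_v$, so the vertex and its polynomial are unchanged.

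Now perform Steps 2 and 3. Points of $Q_v$ of height at least $\beta$ have larger weight than $v$. So $B_1\le\beta$, with equality only if $v$ is in the face. We show that the new vertex is terminal or has $\beta'<\beta$.

*Suppose $e\deg\varphi\ge2$.* Then $\ell\le\beta/2$. The first alternative of (a) gives $\beta'<\beta$. In the second, $\beta'\le(\beta+1)/2$. This is less than $\beta$ if $\beta>1$. If $\beta\le1$, then $\beta'\notin\mathbb Z$ forces $\beta'<1$, and the new vertex is terminal.

*Suppose $e\deg\varphi=1$.* If $B_1<\beta$, use (b). So let $B_1=\beta$. The unit $\tau=y/x^b$ has residue in $k$. Since no translation increases $\nu(y)$, we have $b\notin\mathbb N^s$. Any point $(\alpha^*,\beta^*)\ne v$ of the face would satisfy
$$0\le\alpha^*-\alpha=(\beta-\beta^*)\,b,\qquad\beta^*<\beta,$$
which is impossible. Thus $\ell=0$, and (a) shows that the new vertex is terminal.

Heights lie in $\frac1{\mu!}\mathbb N$. Repeating this, we win or reach a terminal vertex.

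### Step 5. A terminal vertex $(\alpha,\beta)$ wins

If $\nu(z)<|\alpha|$, or if $\nu(z)=|\alpha|$ and $\beta>0$, then $\lambda>\nu(z)$ and we win. Three cases remain.

**Case 1: $\nu(z)=|\alpha|$ and $\beta=0$.** Apply (P) to $z$, so that $\tau=z^e/x^{e\alpha}$, and then apply (X). The vertex polynomial has the form $Z^mW(Z^e)$. We get $g=x'^cg'$, where $g'$ modulo $(x',y)$ is $W(T)$ times a power of $T$. So the order of $g'$ is at most
$$\operatorname{ord}_\varphi W\le\mu/(e\deg\varphi).$$
If $\operatorname{ord}_\varphi W=\mu$, then $e=1$ and $W=(T-c)^\mu$ with $c\in k$, contradicting rigidity.

**Case 2: $\nu(z)>|\alpha|$ and $\alpha$ is integral.** Adjoin $z'=z/x^\alpha$. Then $g=x^{\mu\alpha}g'$. Modulo $(x)$, $g'$ is a sum of distinct monomials in $y,z'$ with unit coefficients. One of them is $y^{i\beta}z'^{\mu-i}$ with $i\ge1$. Its degree is less than $\mu$, because $\beta<1$.

**Case 3: $\nu(z)>|\alpha|$, $\beta=0$ and $\alpha$ is not integral.** We factor $g$ by a Hensel argument. Give $(x,y,z)$ the weights $(\nu(x),\nu(y),|\alpha|)$. The initial form of $g$ is $Z^mG_1$, where
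$$G_1=Z^n+\dots+\bar c\,X^{n\alpha},\qquad\bar c\ne0,\quad n=\mu-m\ge1.$$
Since $n\alpha$ is integral and $\alpha$ is not, $n\ge2$.

Let $I_r$ be the ideal generated by the $x^az^l$ with $a\ge(r-l)\alpha$. We use the same notation in the graded ring. Then $I_nI_m\subset I_\mu$ and $g\in I_\mu$. In the graded ring,
$$I_\mu=Z^mI_n+G_1I_m.\tag{5}$$
Indeed, a monomial of $I_\mu$ with $l\ge m$ lies in $Z^mI_n$. One with $l<m$ equals $X^{n\alpha}M$ with $M\in I_m$. Subtracting $\bar c^{-1}G_1M$ leaves monomials of $I_\mu$ with larger $l$, and we repeat.

Start with lifts $g_1\in I_n$ and $g_2\in I_m$ of $G_1$ and $Z^m$. By (5), we can cancel the initial form of $g-g_1g_2$ by adding to $g_1$ and $g_2$ elements of $I_n$ and $I_m$ of higher weight. The weights of the errors tend to infinity, and $S$ is complete. In the limit $g=g_1g_2$, with $g_1\in I_n$ and with the same initial forms.

The element $zg_2$ has order at most $m+1<\mu$. By induction, moves make it a monomial in $x'$. By unique factorization, $z$ and $g_2$ are then monomials too.

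Finally, $g_1$ is a unit times $x^{n\alpha}$ plus multiples of monomials $x^az^l\in I_n$ with $l\ge1$. These monomials have value at least
$$n|\alpha|+l(\nu(z)-|\alpha|)>n|\alpha|.$$
A move (X) therefore makes $g_1$, and hence $g$, a monomial. ∎

**Corollary 5.** *A minimal chart of size at most two has $N=H$. If $d(R)\le2$, then $d(R)\le\delta(R/P)$.*

*Proof.* Pass to a transform with a minimal chart. Moves do not change $|\mathbb Q^s|$, so by Theorem 4 every nonzero element of $S$ has its value there. Hence $N=H$ and the rational rank is $s$.

A quotient of two elements of equal value becomes a unit after moves, so its residue is algebraic over $k$. Thus $d=\dim S-s=\delta(\hat R/H)\le\delta(R/P)$. ∎

## 5. From $S$ back to $R$

**Lemma 6.** *Take a minimal chart, a basis $w$ of $N$, and nonzero vectors $a_j\in\mathbb N^s$. Some transform satisfying $(*)$ has a minimal chart in which the $w_j/x^{a_j}$ form a basis of $N'$.*

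*Proof.* By (P) and Lemma 2(c), moves lead to a ring $R^*$ with chart parameters $(x',u')$ in which $\pi'$ divides every $x_i$ and $u_i$.

Choose $w_j^0\in R$ with $w_j^0\equiv w_j\pmod{\mathfrak m^M\hat R}$. For large $M$, the tuple $(x',u',w^0)$ is an r.s.p. of $R^*$, and $\nu(w_j^0)>|a_j|$. Adjoining all $w_j^0/x^{a_j}$ gives a transform $R'$ with r.s.p. $(x',u',(w_j^0/x^{a_j})_j)$.

In $R'$ we have $\mathfrak m=(x,u,w^0)\subset(\pi')$. So for large $M$, the element $w_j/x^{a_j}$ lies in $\hat R'$ and is congruent to $w_j^0/x^{a_j}$ modulo $\pi'$. This gives the chart. ∎

**Proposition 7.** *Let $R$ have a minimal chart of size at most two, and let $\mathcal F\subset\hat R\setminus H$ be finite. There is a transform $R'$, satisfying $(*)$ and carrying a minimal chart, in which $\mathcal F$ consists of monomials in $x'$. Moreover, either one of the following can be arranged.*

(a) *$N\hat R'=x'^aN'$ for some $a$.*

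(b) *Suppose that $R$ is quasi-excellent and that $q_1,\dots,q_c\in P$ is an r.s.p. of $R_P$. Then $q_j=x'^aw_j'$, where $w_1',\dots,w_c'\in R'$ are part of a basis of $N'$.*

*Proof.* The case $s=0$ is trivial, so let $s\ge1$.

(a) Let $f$ be the product of the elements of $\mathcal F$. By Theorem 4 we may assume that $f=\epsilon x^a+n$, with $\epsilon$ a unit and $n\in N$. Use Lemma 6 to divide the whole basis of $N$ by $x^ax_1$. Then $f$ is a monomial, and so are its factors.

(b) The map $R_P\to\hat R_H$ is flat, and its closed fibre is regular by quasi-excellence. So the $q_j$ extend to an r.s.p. $q$ of $\hat R_H$ with entries in $H=N$. Write $q=Mw$, where $w$ is a basis of $N$. Then $\det M\notin H$.

Each ideal of minors of $M$ contains $\det M$, so it can be generated by elements outside $H$. Apply (a) and (X) to these generators and to $\mathcal F$. The change of basis in (a) multiplies $M$ by a monomial. So we may assume that each ideal of minors is generated by one monomial in $x$.

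Pivoting repeatedly on an entry that divides all the others gives
$$M=U\operatorname{diag}(x^{d_j})\,U',\qquad U,U'\text{ invertible}.$$
Choose $a$ strictly larger than all $d_j$. Apply Lemma 6 to the basis $U'w$ with $a_j=a-d_j$. Then $q/x^a$ is a basis of $N'$. Its first $c$ entries lie in $R'$ by faithful flatness. ∎

By faithful flatness again, an element of $R'$ that is a monomial in $x'$ in $\hat R'$ is one in $R'$.

**Corollary 8.** *Suppose $d(R)\le2$ and $P\ne\mathfrak m$, and let $\mathcal F\subset R\setminus P$ be finite. Some transform $R'$ has a minimal chart of size $d(R)$ such that $\mathfrak mR'\subset(\pi')$, and such that $\mathcal F$ and all denominators used between $R$ and $R'$ are monomials in $x'$.*

*Proof.* Pass to a transform with a chart of size $d(R)$. Add to $\mathcal F$ the denominators used so far, and generators of $\mathfrak m$ chosen outside $P$. Apply Proposition 7(a) and Lemma 2(c). ∎

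## 6. Producing small charts

**Proposition 9.** *If $D$ is a complete unramified regular local ring and $\delta(D/P)\le1$, then $d(D)\le1$.*

*Proof.* By Cohen's theorem, $D=\Lambda[[t_1,\dots,t_m]]$, where $\Lambda$ is a field or a complete discrete valuation ring. Put $B=D/P$. By prime avoidance, choose the $t_i$ so that $t_1,\dots,t_n$ is a system of parameters of $B/\mathfrak m_\Lambda B$. Let $D_j=\Lambda[[t_1,\dots,t_j]]$, and let $B_j$ be its image in $B$.

We first show that $\delta(B_j)\le1$ for all $j$. For $j\ge n$, the ring $B$ is finite over $B_j$, so $\delta(B_j)=\delta(B)$. Comparing dimensions gives $B_n=B_0[[t_1,\dots,t_n]]$.

For $j<n$, the subring $B_j[t_{j+1}]$ is dense in $B_{j+1}$, so it has the same value group and valuation residue field. From $B_j$ to $B_{j+1}$, the sum of rational rank and residual transcendence degree therefore grows by at most one. The dimension grows by exactly one. Hence $\delta(B_j)\le\delta(B_{j+1})$.

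We now prove $d(D_j)\le1$ by induction. The case $j=0$ is clear. Take a transform of $D_j$ with a chart of size at most one, and perform the same monoidal transforms on $D_{j+1}$. By (1), at each stage the residue fields agree, and adjoining $t_{j+1}$ turns an r.s.p. of the smaller ring into one of the larger.

Appending $t_{j+1}$ to $u$ shows that $d(D_{j+1})\le2$. Corollary 5 then gives $d(D_{j+1})\le\delta(B_{j+1})\le1$. ∎

**Proposition 10.** *If $R$ is any unramified regular local ring and $\delta(R/P)\le1$, then $d(R)\le1$.*

*Proof.* We may assume $P\ne\mathfrak m$. Proposition 9 and Corollary 8 give monoidal transforms $\hat R=C_0\subset\dots\subset C_l=C$ with two properties. First, $C$ has a chart of size at most one. Second, with $I=\mathfrak mC$, there is $n$ such that $I^n\subset aC$ for every denominator $a$.

We prove the following by induction on $i$.

*Given an r.s.p. $v$ of $C_i$, a finite set $\mathcal F\subset C_i$ and $M\ge2$, there is a transform $R_i\subset C$ of $R$ with the same residue field as $C_i$, with an r.s.p. congruent to $v$ modulo $I^M$, and with $\mathcal F\subset R_i+I^M$.*

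For $i=0$, take $R_0=R$. For the inductive step, let $(a,b,c)$ be an r.s.p. of $C_i$ with $C_{i+1}=C_i[t]_\nu$ and $t=b/a$. By (1), the given r.s.p. of $C_{i+1}$ is $U\cdot(a,c,\tilde\varphi(t))$ for an invertible matrix $U$. The entries of $U$ and the elements of $\mathcal F$ are quotients of polynomials in $t$ over $C_i$, with unit denominators.

Apply the inductive statement, with exponent $M+n$, to $(a,b,c)$ and to the coefficients of these polynomials and of $\tilde\varphi$. Denote the approximations by primes. Since $I^{M+n}\subset aI^M$, the quotient $t'=b'/a'$ lies in $C$ and is congruent to $t$ modulo $I^M$.

Put $R_{i+1}=R_i[t']_\nu$. By (1), it has the required residue field and has r.s.p. $(a',c',\tilde\varphi'(t'))$. It contains approximations of $\mathcal F$ and of $U$. Multiplying this r.s.p. by $U'$ completes the induction.

For $i=l$ we obtain $\hat R_l\cong\hat C$, compatibly with $\nu$. So $R_l$ has a chart of size at most one. ∎

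We turn to singular rings.

**Lemma 11.** *Let $A$ be a noetherian local ring with a semivaluation such that $A_P$ is regular. Let $B$ be a regular local blow-up of $A/P$. Then $A$ has a regular local blow-up $C$ whose quotient by its support is $B$. A chart on $B$ lifts to a chart of the same size on $C$.*

*Proof.* Lift the generators of $B$ to obtain a local blow-up $A_1$ with $A_1/P_1=B$, where $P_1$ is the support. Choose an r.s.p. $q_1,\dots,q_h\in P_1$ of $A_P$, and $b\in A_1\setminus P_1$ with $bP_1\subset(q)$. Put $C=A_1[q/b]_\nu$.

Then $P_1\subset(q/b)C$, so $C/(q/b)=B$. The maximal ideal of $C$ is thus generated by $h+\dim B\le\dim C$ elements, and $C$ is regular. To lift a chart, take the preimage of $N$ and lifts of $x,u$. ∎

**Lemma 12.** *Let $A$ be a quasi-excellent local domain with $P=0$. If $\hat A/H$ has a regular local blow-up with a chart of size at most one, then so does $A$.*

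*Proof.* We may assume that $A$ is not a field. Since $H\cap A=0$, the ring $\hat A_H$ is regular. Choose $c\in\hat A\setminus H$ annihilating the kernel of $\hat A\to\hat A_H$.

Lemma 11 gives a regular local blow-up of $\hat A$ with a chart of size at most one. Apply Corollary 8 to it, with $\mathcal F$ consisting of $c$ and a common denominator of its generators. Call the result $C$.

Let $\Sigma$ be the multiplicative set of elements of $\hat A$ that are monomials in $x'$ in $C$. If an element of $\Sigma^{-1}\hat A$ is such a monomial, its numerator is in $\Sigma$. All denominators and units inverted in constructing $C$ are such monomials. By induction along the construction, $C$ lies in the image of $\Sigma^{-1}\hat A$. Hence
$$C=\hat A[f_1/g,\dots,f_n/g]_\nu\qquad\text{with }g\in\Sigma,$$
and we may take $g$ divisible by $c$. Since $\mathfrak mC\subset(\pi')$, we have $\mathfrak m^MC\subset gC$ for some $M$.

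Let $J\subset A$ be the ideal with $J\hat A=(f_1,\dots,f_n,g)+\mathfrak m^M\hat A$. Then $JC=gC$. Choose $g_0\in J$ of least value, so that $\nu(g_0)=\nu(g)$. Put $A'=A[J/g_0]_\nu$. Let $C^*$ be the localization of $A[J/g_0]\otimes_A\hat A\subset\hat A[1/g_0]$ at the centre of $\nu$.

In $C^*$, the element $g/g_0$ is a unit. So $g$, and hence $c$, is a nonzerodivisor. Therefore $C^*\to\hat A_H$ is injective, and its image is $C$.

The rings $A'$ and $C^*$ agree modulo every power of $\mathfrak m$. Thus $\hat A'\cong\hat C$, so $A'$ is regular and has the required chart. ∎

**Proposition 13.** *Let $A$ be a quasi-excellent local domain with $P=0$ and $\delta(A)\le1$. Then $A$ has a regular local blow-up with a chart of size at most one.*

*Proof.* Write $B=\hat A/H$ as a quotient of a complete unramified regular local ring $D$. By Proposition 9, some transform $D'$ has a minimal chart of size at most one.

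The quotient $B'$ of $D'$ by its support is an excellent local blow-up of $B$. By Corollary 5, the quotient of $\hat B'$ by its support is the regular ring $S$ of that chart. Apply Lemma 12 to $B'$, and then to $A$. ∎

## 7. Arbitrary rank and the infinite sequence

We return to a valuation $\nu$ as in §1. Its rational rank is finite, so its value group $\Gamma$ is countable and has finite rank.

If $\Gamma\ne0$, let $\Gamma_1$ be its smallest nonzero convex subgroup, embedded in $\mathbb R$. Let $\nu'$ be the coarsening of $\nu$ with group $\Gamma/\Gamma_1$. For $f\in V$, put $\bar\nu(f)=\nu(f)$ if $\nu(f)\in\Gamma_1$, and $\bar\nu(f)=\infty$ otherwise.

On any local blow-up $R$ of $A$, $\bar\nu$ is a semivaluation whose support $P$ is the centre of $\nu'$. Local blow-ups along $\bar\nu$ are local blow-ups along $\nu$. We have
$$\delta(R_P,\nu')+\delta(R/P,\bar\nu)\le\delta(R,\nu)\le\delta(A,\nu).\tag{6}$$
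To see the first inequality, use $\dim R_P+\dim R/P\le\dim R$. Also, from $\operatorname{Frac}(R/P)$ to $k_{\nu'}$, the sum of the rational rank and the residual transcendence degree of $\bar\nu$ grows by at most the transcendence degree of this field extension.

For Lemmas 14 and 15, assume that $A$ is quasi-excellent and $\delta(A,\nu)\le1$. Both terms on the left of (6) are then at most one. Define *good* by induction on the rank: a regular local blow-up $R$ is good if $\nu$ is trivial, or if $d(R,\bar\nu)\le2$ and $R_P$ is good for $\nu'$.

**Lemma 14.** *$A$ has a good local blow-up. If $A$ is regular and unramified, then $A$ is good.*

*Proof.* Induct on the rank. The second assertion follows from Proposition 10, since $A_P$ is again unramified.

For the first, let $A_P[f_1,\dots,f_n]_{\nu'}$ be good. If $f_i\notin V$, then $\nu'(f_i)=0$, and we may replace $f_i$ by $1/f_i$. Thus $A_1=A[f_1,\dots,f_n]_\nu$ has good localization at its support $P_1$. Apply Proposition 13 to $A_1/P_1$, and then Lemma 11. This does not change the localization at the support. ∎

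**Lemma 15.** *If $R$ is good and $\mathcal F\subset R\setminus\{0\}$ is finite, then $\mathcal F$ consists of monomials in one r.s.p. of some good transform of $R$.*

*Proof.* By induction on the rank, there are monoidal transforms $R_P=E_0\subset\dots\subset E_l$ along $\nu'$ such that $E_l$ is good and $\mathcal F$ is monomial in $E_l$. We construct transforms $R_i$ of $R$ with $(R_i)_{P_i}=E_i$ and $d(R_i,\bar\nu)\le2$, starting with $R_0=R$.

Given $R_i$, Corollary 5 and (6) let us assume that it has a minimal chart of size at most one. Choose an r.s.p. $q$ of $E_i$, with entries in $R_i$, such that $(q_1,q_2)$ is the next centre. By Proposition 7(b), we may assume that $q_j=x^aw_j$, where the $w_j\in R_i$ extend to a basis $w_1,\dots,w_h$ of $N$.

Order $w_1,w_2$ so that $\nu(w_1)\le\nu(w_2)$, and put $R_{i+1}=R_i[w_2/w_1]_\nu$. Its localization at the centre of $\nu'$ is $E_{i+1}$. By (1), the ideal $(w_1,w_3,\dots,w_h)$ gives a chart on $R_{i+1}$, with the same $x$ and with at most one entry added to $u$. So $d(R_{i+1},\bar\nu)\le2$.

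Finally, pass to a minimal chart on a transform of $R_l$, still denoted $R_l$. Choose an r.s.p. $q$ of $E_l$, with entries in $R_l$, in which $\mathcal F$ is monomial. Each $f\in\mathcal F$ equals $(b_f/c_f)\,q^{n_f}$ with $b_f,c_f\in R_l\setminus P_l$.

Apply Proposition 7(b) to $q$ and to all $b_f,c_f$. The resulting ring is good. In it, each $f$ is a unit times a Laurent monomial in $(x',w')$. Since $f$ lies in the ring, the exponents are nonnegative. ∎

**Lemma 16.** *Let $\mathcal C$ be a class of regular local rings birationally dominated by $V$. Suppose that for each $R\in\mathcal C$, every finite subset of $R\setminus\{0\}$ becomes monomial in one r.s.p. of some transform belonging to $\mathcal C$. Then every $R\in\mathcal C$ has a monomializing sequence.*

*Proof.* For each $\gamma\in\nu(R\setminus\{0\})$, choose finitely many nonzero generators of $P_\gamma=\{f\in R:\nu(f)\ge\gamma\}$. One of them, $g_\gamma$, has value $\gamma$. Enumerate the countable set of all these generators and their nonzero differences. At stage $n$, pass to a transform in $\mathcal C$ in which the first $n$ of them are monomials.

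If $g$, $h$ and $g-h$ are monomials in one r.s.p., then one of $g,h$ divides the other, by uniqueness of expansions. (This device is used by Bierstone and Milman.) So for each $\gamma$, at all late stages $P_\gamma R_i=g_\gamma R_i$. Every $f\in R$ of value $\gamma$ is then a unit times the monomial $g_\gamma$.

Moreover, if $\gamma\le\gamma'$, then $g_\gamma$ divides $g_{\gamma'}$ at all late stages. Hence each nonzero element of $V$, being a quotient of two elements of $R$, is a monomial at all late stages. ∎

**Proof of Theorem A.** If $\delta(A,\nu)\le1$, apply Lemmas 14, 15 and 16 to the class of good rings.

If $\operatorname{char}k=0$, we use two theorems of Hironaka and Temkin [H, T1, T3]. First, an integral noetherian quasi-excellent $\mathbb Q$-scheme has a resolution of singularities. Second, on a regular such scheme, a nonzero ideal becomes locally monomial and principal after finitely many blow-ups with regular centres. The local blow-up of a regular centre $(a,b_1,\dots,b_m)$, with $\nu(a)$ least, is a transform: adjoin the $b_i/a$ one at a time. So Lemma 16 applies to the nonempty class of all regular local blow-ups of $A$. ∎

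**Proof of Theorem B.** In case 1 there is a chart of size at most two with $N=0$. In case 2, Proposition 10 gives $d(R)\le1$. By Corollary 8, Lemma 16 applies to the class of transforms $R'$ of $R$ with $d(R')\le2$. None of these steps uses excellence. ∎
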